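\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{proposition}[thm]{PROPOSITION}
\newtheorem{corollary}[thm]{COROLLARY}

\title[Spectral inequalities down to codimension one]{Spectral inequalities for the Schr\"odinger operator down to codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the spectral inequality for $-\Delta_g+V$ in $\R^d$ when $g$ is Lipschitz, $V$ belongs to the critical class $L^{d/2}$, and the observation is made on a uniformly distributed set of any dimension $s>d-1$. The range of $s$ and the exponential rate are optimal. The same argument proves the conjecture of Logunov and Malinnikova: for $\dv(A\nabla v)=0$ in $\R^n$ with $A$ Lipschitz, smallness of $\nabla v$ propagates from every set of dimension larger than $n-2$.
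\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

Let $g$ be a Riemannian metric on $\R^d$, $d\ge1$, $\varrho$ a positive density and $V$ a real potential. We study the spectral projectors $\Pi_\mu=\mathbf 1_{(-\infty,\mu)}(H)$ of
\[
H=-\varrho^{-1}\dv(\varrho g^{-1}\nabla\,\cdot\,)+V\qquad\text{in }L^2(\R^d;\varrho\ud x).
\]
The choice $\varrho=\sqrt{\det g}$ gives $-\Delta_g+V$. For this operator Lebeau and Moyano \cite{LeM} proved that
\[
\|\Pi_\mu f\|_{L^2(\R^d)}\le Ce^{C\sqrt{\mu_+}}\|\Pi_\mu f\|_{L^2(\omega)},\qquad \mu_+=\max(\mu,0),
\]
when $\omega$ is thick and $g-Id$ and $V$ are analytic and decay at infinity. We extend this inequality to the limits of its validity in three respects: the regularity of $g$, the integrability of $V$, and the dimension of $\omega$. Holomorphic extension is replaced by a rigidity property of the limits of $N^{-1}\log|u|$, where $u$ solves an elliptic equation and its doubling index $N$ tends to infinity.

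\subsection{Geometric conditions on the observation}
Let $d-1<s\le d$, $R>0$ and $0<\gamma\le 1/2$. We observe with Borel measures $\nu$ on $\R^d$ such that
\begin{equation}\label{thick}
\nu(B(x,r))\le r^s\quad(0<r\le1),\qquad \nu(B(x,R))\ge\gamma,\qquad\forall x\in\R^d.
\end{equation}
A set $\omega$ is thick if $\inf_x|\omega\cap B(x,R)|>0$ for some $R$. A multiple of $\mathbf 1_\omega\ud x$ then satisfies \eqref{thick} with $s=d$. Thinner sets are measured by the Hausdorff content
$\mathcal H^s_\infty(E)=\inf\{\sum r_j^s:\ E\subset\bigcup B(x_j,r_j)\}$.
The value of an $H^1$ function at a point means the limit of its averages. This limit exists $\nu$-almost everywhere; see \eqref{trace}.

\subsection{Main result: the spectral inequality}
Set $p=d/2$ if $d\ge3$, fix any $p\in(1,\infty)$ if $d=2$, and set $p=1$ if $d=1$. Write
\[
[V]_r=\sup_{x\in\R^d}r^{2-d/p}\|V\|_{L^p(B(x,r))}.
\]
Our hypotheses are
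\begin{align}
&g,\ g^{-1},\ \varrho,\ \varrho^{-1}\ \text{are bounded and Lipschitz on }\R^d,\label{Hg}\\
&[V]_r\to0\quad\text{as }r\to0.\label{HV}
\end{align}
For $d\ge3$, \eqref{HV} allows any $V\in L^{d/2}+L^\infty$ and any periodic $V\in L^{d/2}_{loc}$. We call $V$ \emph{subcritical} if $[V]_r\le C_0r^\vartheta$ for $r\le1$ and some $\vartheta\in(0,1]$. This holds if $V$ is uniformly locally in $L^{\tilde p}$ with $\tilde p>d/2$, and it follows from \eqref{HV} if $d\le2$.

\begin{thm}\label{main}
Assume \eqref{Hg} and \eqref{HV}, and let $d-1<s\le d$ and $R>0$. There is $C>0$, and for each $\gamma\in(0,1/2]$ there is $C_\gamma>0$, such that for every $\nu$ satisfying \eqref{thick}, every $\mu\in\R$ and every $f\in L^2(\R^d)$,
\begin{equation}\label{spec}
\|\Pi_\mu f\|_{L^2(\R^d)}\le C_\gamma\,\gamma^{-C\sqrt{\mu_+}}\,\|\Pi_\mu f\|_{L^2(\nu)}.
\end{equation}
If $V$ is subcritical, one can take $C_\gamma=\gamma^{-C}$.
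\end{thm}

\begin{corollary}\label{cor}
Let $\omega$ be a Borel set with $\mathcal H^s_\infty(\omega\cap B(x,R))\ge\gamma$ for all $x$. Then the conclusion of Theorem \ref{main} holds with $\|\Pi_\mu f\|_{L^2(\nu)}$ replaced by
$\big(\sum_{k\in\Z^d}\sup_{\omega\cap B(k,R)}|\Pi_\mu f|^2\big)^{1/2}$.
\end{corollary}

The range of $s$ and the rate are optimal already for $H=-\Delta$. Take $F\ne0$ with $\hat F\in C_0^\infty(B_1)$, and $f_k=F(x)\sin^k(\pi x_1)$, whose frequencies are smaller than $\pi k+1$. The function $f_1$ vanishes on $\Z\times\R^{d-1}$, so $s=d-1$ is impossible. On $\omega=\{\operatorname{dist}(x_1,\Z)<\gamma\}$ we have $\|f_k\|_{L^2(\omega)}\le C(\pi\gamma)^k$, while $\|f_k\|_{L^2}\ge c2^{-k}$. Hence the exponent $\sqrt\mu\log(1/\gamma)$ cannot be lowered; compare \cite{Ko}.

For $d\ge3$ the hypotheses on the coefficients are also sharp in their scales. There are compactly supported eigenfunctions with $V=0$ and $g$ H\"older of every order less than $1$ \cite{Fi}. There are compactly supported solutions of $\Delta u=Vu$ with $V\in L^{\tilde p}$, for any $\tilde p<d/2$ \cite{KT2}.

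We leave two finer questions open. For critical $V$ we do not show that $C_\gamma$ is polynomial in $1/\gamma$. We also do not treat the logarithmic gauges at $s=d-1$, which are available for analytic coefficients \cite{HWW,Xi}.

\subsection{A companion result: gradients of solutions}

\begin{thm}\label{grad}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, $\mathcal K\subset\Omega$ a compact set, and $A$ a real symmetric, uniformly elliptic, Lipschitz matrix on $\Omega$. Let $n-2<s\le n$. There is $C\ge2$ such that, whenever $\dv(A\nabla v)=0$ in $\Omega$ and $E\subset\mathcal K$ satisfies $\mathcal H^s_\infty(E)\ge\gamma$ with $0<\gamma\le1/2$,
\[
\sup_{\mathcal K}|\nabla v|\le C\Big(\sup_E|\nabla v|\Big)^{\delta}\Big(\sup_\Omega|\nabla v|\Big)^{1-\delta},\qquad \delta=\frac1{C\log(1/\gamma)}.
\]
\end{thm}

The example $v=y_1y_2$ excludes $s=n-2$.

\section{Context and earlier work}

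\subsection{Spectral inequalities}
For open sets in compact manifolds the inequality goes back to \cite{LR,JL}. For the flat Laplacian and thick sets it is the Logvinenko--Sereda theorem, whose sharp form is due to Kovrijkine \cite{Ko}. After \cite{LeM}, Burq and Moyano \cite{BM1,BM2} treated Lipschitz metrics with $V=0$. The closest result to ours is that of Le Balc'h and Martin \cite{LBM}, who allow $V\in L^\infty$. These three papers require $s\ge d-c_d$ for a small constant $c_d$, and the full range is stated as an open problem in \cite{LBM}.

The range $s>d-1$ was known for $d=1$ (see \cite{Zh,LBM}), for the Euclidean Laplacian \cite{GLMO,HWW}, and for analytic coefficients \cite{Xi}. Singular potentials were treated in \cite{DRST} for observation on equidistributed balls. By the Lebeau--Robbiano method \cite{LR,Mi}, Theorem \ref{main} also gives null-controllability of $\partial_t+H$ from every thick set, in any time, under \eqref{Hg} and \eqref{HV}.

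\subsection{Propagation of smallness}
Logunov and Malinnikova \cite{LM} proved propagation of smallness for gradients when $s>n-1-c_n$, and conjectured it for $s>n-2$. The planar case is known (see \cite{Zh}), and Foster and Gallegos \cite{FG} proved the conjecture for harmonic functions. Malinnikova and Zhu \cite{MZ} recently obtained doubling and Remez-type inequalities for solutions of Schr\"odinger equations whose potential has an integrability exponent above half the dimension.

We use several known ideas. The counting of scales at which the doubling index is almost constant follows Cheeger, Naber and Valtorta \cite{CNV}, whose constants depend on the index. The strategy of making the index drop by a fixed factor comes from \cite{Lo,LM}. Our Carleman estimate combines H\"ormander's pseudoconvexity \cite[Ch.~XXVIII]{Ho} with two devices of Koch and Tataru \cite{KT1}: convexified logarithmic weights, and localization at the scale $\tau^{-1/2}$. The norms in Lemma \ref{approx} are modelled on \cite{HT}, and the derivation of doubling follows the scheme of \cite{Ba}.

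The main new ingredient is Lemma \ref{rigid}. It yields a cone-splitting statement, Lemma \ref{split}, that is uniform in the index. This may be seen as a codimension two form of Logunov's simplex and hyperplane lemmas \cite{Lo}.

\subsection{Outline}
Section \ref{s3} states a local interpolation inequality, Proposition \ref{interp}, and establishes the Carleman estimate on which it rests. Section \ref{s4} analyses the doubling index and proves the proposition. Section \ref{s5} constructs an elliptic extension of $\Pi_\mu f$. The theorems are deduced in Section \ref{s6}.

\section{Carleman estimates and an interpolation inequality}\label{s3}

Let $n=d+1$, $y=(x,t)\in\R^d\times\R$ and $B_r=B(0,r)$. We consider $H^1$ weak solutions, with values in $\R^m$, of
\begin{equation}\label{eq}
\dv(A\nabla u+\Gamma u)=W(x)u.
\end{equation}
Here $A(y)$ is a real symmetric Lipschitz matrix acting on the gradient of each component, $\Gamma(y):\R^m\to\R^{n\times m}$ is linear and bounded, and $W$ is a real function on $\R^d$. If $W\ne0$, we require $A$ to be block diagonal with respect to $(x,t)$.

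Put $q=2p/(p-1)\in(2,\infty]$, $Y=L^q_xL^2_t$ and $Y'=L^{q'}_xL^2_t$. The inequalities of Sobolev, Minkowski and H\"older give
\begin{equation}\label{sob}
\|u\|_Y\le C\|u\|_{H^1(\R^n)},\qquad \|Wu\|_{Y'}\le\|W\|_{L^p(\R^d)}\|u\|_Y .
\end{equation}
We call $u$ an \emph{$\eps$-solution} in a ball of radius $r$ if \eqref{eq} holds there with
\[
\|A-I\|_\infty+r\|\nabla A\|_\infty+r\|\Gamma\|_\infty+[W]_r\le\eps .
\]
This notion is invariant under translations and dilations, and it passes to smaller balls. By \eqref{sob}, Caccioppoli's inequality holds when $\eps$ is small. Two types of solutions will occur, each with its set $\Sigma$ of admissible centres.
\begin{itemize}
\item[(E)] $u$ is even in $t$, and $\Sigma=\{t=0\}$.
\item[(G)] $m=n$, $u$ is a gradient, $\dv(Au)=0$, $W=0$, and $\Sigma=\R^n$.
\end{itemize}

Write $M(y,r)=\big(|B_r|^{-1}\int_{B(y,r)}|u|^2\big)^{1/2}$, and let $u_r(y)$ be the mean of $u$ on $B(y,r)$. Suppose that $\nu(B(y,r))\le r^{n-2+a}$ for $r\le1$, where $a>0$. Poincar\'e's inequality and Fubini's theorem give
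\[
\int|B_r|^{-1}\!\!\int_{B(y,r)}|u-u_r(y)|^2\ud z\ud\nu(y)\le Cr^{a}\|\nabla u\|^2_{L^2(\supp\nu+B_r)} .
\]
Summing over dyadic radii, we see that $u_r$ converges $\nu$-a.e.\ and in $L^2(\nu)$. The limit, still denoted $u$, depends continuously on $u\in H^1$, and
\begin{equation}\label{trace}
\big\|M(\cdot,r)-|u|\big\|_{L^2(\nu)}\le Cr^{a/2}\|\nabla u\|_{L^2(\supp\nu+B_r)}\qquad(r\le1).
\end{equation}
This argument is valid in any dimension.

\begin{proposition}\label{interp}
Let $n-2<s\le n$. There are $\eps,C>0$, depending only on $n,m,p,s$, with the following property. Let $u$ be an $\eps$-solution of type (E) or (G) in $B_8$, with $[W]_r\le\Theta(r)$ for $r\le1$, where $\Theta(r)\to0$ as $r\to0$. Let $\nu$ be a measure on $\Sigma\cap\overline B_{1/2}$, of mass at least $\gamma\in(0,1/2]$, with $\nu(B(y,r))\le r^s$ for $r\le1$. Then
\begin{equation}\label{interpeq}
\|u\|_{L^2(B_{1/2})}\le e^{\tau_\gamma}\|u\|_{L^2(\nu)}^{\delta}\|u\|_{L^2(B_8)}^{1-\delta},\qquad\delta=\frac1{1+C\log(1/\gamma)} .
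\end{equation}
Here $\tau_\gamma\ge1$ depends only on $\gamma$, $\Theta$ and $n,m,p,s$. It is independent of $\gamma$ if $\Theta(r)=C_0r^\vartheta$.
\end{proposition}

The proof occupies this section and the next.

\subsection{Harmonic approximation with exponential weights}
We use the uniform Sobolev inequality of Kenig, Ruiz and Sogge \cite[Theorem 2.2]{KRS}. For $d\ge3$ and $q=2d/(d-2)$, all Schwartz functions $w$ satisfy
\begin{equation}\label{krs}
\|w\|_{L^q(\R^d)}\le C_d\|(\Delta+b\cdot\nabla+b_0)w\|_{L^{q'}(\R^d)},\qquad\forall b\in\mathbb C^d,\ b_0\in\mathbb C .
\end{equation}

\begin{lemma}\label{approx}
There are $\eps_0,C>0$ such that the following holds. Let $\zeta\in\R^n$ with $\sigma=|\zeta|\ge1$, and let $u$ solve \eqref{eq} in $B_4$ with
$\sigma\|A-I\|_\infty+\|\Gamma\|_\infty+[W]_4\le\eps\le\eps_0$.
Then there is a harmonic function $u_0$ in $B_2$ such that
\[
\|e^{\zeta\cdot y}(u-u_0)\|_{L^2(B_2)}+\sigma^{-1}\|e^{\zeta\cdot y}\nabla(u-u_0)\|_{L^2(B_2)}\le C\eps\|e^{\zeta\cdot y}u\|_{L^2(B_4)} .
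\]
\end{lemma}

\begin{proof}
Let $D=\nabla-\zeta$ and $P=D\cdot D$, with symbol $\sigma^2-|\xi|^2-2i\zeta\cdot\xi$. Define
\[
\|v\|_X=\sigma^{-1/2}\|(\sigma+|\xi|)\hat v\|_{2},\qquad\|F\|_{X'}=\sigma^{1/2}\|(\sigma+|\xi|)^{-1}\hat F\|_{2},
\]
and give $Z=X\cap Y$ and $Z'=X'+Y'$ their usual norms. All constants below are independent of $\zeta$.

\emph{Step 1: a parametrix.} Fix an even $\beta_0\in C_0^\infty(\R)$ equal to $1$ on $[-1,1]$, and $\chi_0\in C_0^\infty(B_4)$ equal to $1$ on $B_3$. Let $\mathcal B$ be the Fourier multiplier $\beta_0(\zeta\cdot\xi/(c\sigma))$. It is an average of the translations by $h\zeta/\sigma$ against the kernel $c\check\beta_0(ch)$, so it is bounded on $X,Y,X',Y'$. Only $|h|\le8$ contributes to $\chi_0\mathcal B\chi_0$. We can therefore fix $c>0$ so that $\chi_0\mathcal B\chi_0$ has norm at most $1/2$ on $Z$ and on $Z'$.

Let $T$ be the multiplier $(1-\mathcal B)/P$. Its symbol is bounded by $C/G$, where $G(\xi)=\big||\xi|^2-\sigma^2\big|+\sigma$. We claim that $T:Z'\to Z$ is bounded.

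Since $(\sigma+|\xi|)^2\le C\sigma G$, $T$ maps $X'$ to $X$.

Next, both $T$ and $(\Delta+\sigma^2+i\sigma)^{-1}$ map $Y'$ to $Y$. By Plancherel's theorem in $t$ and Minkowski's inequality, it suffices to prove uniform $L^{q'}_x\to L^q_x$ bounds at each fixed frequency $\xi_n$. For $d\ge3$, \eqref{krs} thus gives the bound for the resolvent, and also $\|TF\|_Y\le C\|(1-\mathcal B)F\|_{Y'}$. For $d\le2$ the bounds follow from the Hausdorff--Young inequality, because
\[
\sup_{E\in\R}\int_{\R^d}\big(\big||\xi'|^2-E\big|+1\big)^{-p}\ud\xi'<\infty .
\]

Taking the imaginary part of $\langle(\Delta+\sigma^2+i\sigma)^{-1}F,F\rangle$, we obtain $\sigma^{1/2}\|\hat F/G\|_2\le C\|F\|_{Y'}$. This controls the frequencies $|\xi|\le2\sigma$ in $\|TF\|_X$. The other frequencies are controlled by $\|F\|_{H^{-1}}\le C\|F\|_{Y'}$. Thus every multiplier bounded by $C/G$ maps $Y'$ to $X$, and by duality $X'$ to $Y$. The claim follows.

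We draw two consequences. If $v\in H^1$ is supported in $B_3$, then $v=\chi_0\mathcal B\chi_0v+\chi_0TPv$, so
\begin{equation}\label{apriori}
\|v\|_Z\le C\|Pv\|_{Z'} .
\end{equation}
If $F\in Z'$, then $w=T\chi_0(1-\chi_0\mathcal B\chi_0)^{-1}F$ satisfies
\begin{equation}\label{solve}
Pw=F\ \text{ in }B_3,\qquad\|w\|_Z\le C\|F\|_{Z'} .
\end{equation}

\emph{Step 2: the approximation.} Put $v=e^{\zeta\cdot y}u$ and normalize $\|v\|_{L^2(B_4)}=1$. Caccioppoli's inequality, with the weight included in the cutoff, gives $\|Dv\|_{L^2(B_3)}\le C\sigma$. We have
\[
Pv=D\cdot J+Wv,\qquad J=(I-A)Dv-\Gamma v,\qquad\|J\|_{L^2(B_3)}\le C\eps .
\]
Take $\chi\in C_0^\infty(B_3)$ equal to $1$ on $B_2$, and set $F=D\cdot(\chi J)+W\chi v$. By \eqref{sob},
\[
\|F\|_{Z'}\le C\eps\sigma^{1/2}+C\eps\|\chi v\|_Z .
\]
The difference $P(\chi v)-F=2\nabla\chi\cdot Dv+v\Delta\chi-\nabla\chi\cdot J$ is $O(\sigma)$ in $L^2$, hence $O(\sigma^{1/2})$ in $X'$. For small $\eps_0$, \eqref{apriori} therefore gives $\|\chi v\|_Z\le C\sigma^{1/2}$, and so $\|F\|_{Z'}\le C\eps\sigma^{1/2}$.

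With $w$ as in \eqref{solve}, $P(v-w)=0$ in $B_2$ and $\|w\|_X\le C\eps\sigma^{1/2}$. The function $u_0=e^{-\zeta\cdot y}(v-w)$ has the required properties.
\end{proof}

\subsection{A Carleman estimate on the cylinder}
Write $y=e^\ell\theta$ with $\theta\in S^{n-1}$. The metric $|y|^{-2}\ud y^2$ makes $\R^n\setminus\{0\}$ the cylinder $\R\times S^{n-1}$. We denote by $\bar\nabla$ its covariant derivative and by $\psi''$ the corresponding Hessian of $\psi$. Lengths and scalar products of such objects are taken in this metric.

\begin{proposition}\label{carl}
For every $K\ge1$ there are $\eps,\tau_0>0$ with the following property. Let $\Omega'\subset\Omega\Subset\R^n\setminus\{0\}$ be open sets, with $\Omega'$ at cylindrical distance at least $1/K$ from the complement of $\Omega$. Let $\psi$, $\lambda$ and $0<\kappa\le1$ be smooth on $\overline\Omega$, and suppose that, for all tangent vectors $\xi$,
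\begin{gather}
K^{-1}\le|\bar\nabla\psi|\le K,\qquad|\psi''|+|\bar\nabla\psi''|+|\lambda|+|\bar\nabla\lambda|+|\bar\nabla\kappa|\le K\kappa,\label{c1}\\
\begin{gathered}
\psi''(\xi,\xi)+\lambda|\xi|^2+K\kappa\langle\bar\nabla\psi,\xi\rangle^2\ge K^{-1}\kappa|\xi|^2,\\
\psi''(\bar\nabla\psi,\bar\nabla\psi)-\lambda|\bar\nabla\psi|^2\ge K^{-1}\kappa .
\end{gathered}\label{c2}
\end{gather}
Let $\tau\ge\tau_0$, and let $u$ solve \eqref{eq} in $\Omega$, where almost everywhere
\begin{equation}\label{c3}
|A-I|+|y||\nabla A|+|y||\Gamma|+[W]_{|y|/\sqrt\tau}\le\eps\kappa(y).
\end{equation}
Then
\begin{equation}\label{carleq}
\int_{\Omega'}\kappa e^{2\tau\psi}|u|^2\frac{\ud y}{|y|^2}\le\int_{\Omega\setminus\Omega'}e^{2\tau\psi}|u|^2\frac{\ud y}{|y|^2}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\mathcal L=\dv(A\nabla\cdot)$ and $\|w\|_U^2=\int_Ue^{2\tau\psi}|w|^2|y|^{-2}\ud y$.

\emph{Step 1: the principal part.} We show that
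\begin{equation}\label{L2}
\tau^{3/2}\|\kappa^{1/2}w\|_\Omega\le C\||y|^2\mathcal Lw\|_\Omega,\qquad w\in C_0^\infty(\Omega).
\end{equation}
It suffices to treat a real scalar $w$. Set $v=e^{\tau\psi}|y|^{(n-2)/2}w$. For the rest of this step, derivatives and integrals are those of the cylinder, and we drop the bars. By \eqref{c3}, $|A-I|+|\nabla A|\le C\eps\kappa$ in this sense too. Let $\Xi=A\nabla\psi$, regarded as a derivation, and $c_n=(n-2)^2/4$. Then
\[
e^{\tau\psi}|y|^{(n+2)/2}\mathcal Lw=\mathcal Sv+\mathcal Tv+O(\kappa)(|\nabla v|+\tau|v|),
\]
where
\[
\mathcal Sv=\dv(A\nabla v)+(\tau^2\Xi\psi-c_n)v,\qquad\mathcal Tv=-2\tau\Xi v-\tau(\Delta\psi+2\lambda)v .
\]
Let $E=\int\kappa(|\nabla v|^2+\tau^2v^2)$. We integrate by parts, using $\nabla\Xi=\psi''+O(\eps\kappa)$ and \eqref{c1}. Up to errors $O(\eps+\tau^{-1})E$,
\begin{align*}
-2\int\dv(A\nabla v)\,\Xi v&=\int2\psi''(\nabla v,\nabla v)-\Delta\psi|\nabla v|^2,\\
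-2\int(\tau^2\Xi\psi-c_n)v\,\Xi v&=\tau^2\int\big(2\psi''(\nabla\psi,\nabla\psi)+\Delta\psi|\nabla\psi|^2\big)v^2,\\
-\int(\Delta\psi+2\lambda)v\,\mathcal Sv&=\int(\Delta\psi+2\lambda)\big(|\nabla v|^2-\tau^2|\nabla\psi|^2v^2\big).
\end{align*}
Adding these identities gives, up to the same error,
\[
\frac{\langle\mathcal Sv,\mathcal Tv\rangle}{2\tau}=\int\psi''(\nabla v,\nabla v)+\lambda|\nabla v|^2+\tau^2\big(\psi''(\nabla\psi,\nabla\psi)-\lambda|\nabla\psi|^2\big)v^2 .
\]
Also $\int\kappa\langle\nabla\psi,\nabla v\rangle^2\le C\tau^{-2}\|\mathcal Tv\|_2^2+C(\eps^2+\tau^{-2})E$. For small $\eps$ and large $\tau$, \eqref{c2} now yields
\[
\tau E\le C\big(2\langle\mathcal Sv,\mathcal Tv\rangle+\|\mathcal Tv\|_2^2\big)\le C\|\mathcal Sv+\mathcal Tv\|_2^2\le C\||y|^2\mathcal Lw\|_\Omega^2+CE .
\]
This proves \eqref{L2}.

\emph{Step 2: gluing local approximations.} Choose a cutoff $\chi$ equal to $1$ within cylindrical distance $1/(4K)$ of $\Omega'$, and supported within distance $1/(2K)$. Cover $\supp\chi$ by balls $B(y_j,h_j/2)$, with $y_j\in\supp\chi$ and $h_j=|y_j|\tau^{-1/2}$, so that the balls $B_j^*=B(y_j,5h_j)$ have bounded overlap. Take $\chi_j\in C_0^\infty(B(y_j,h_j))$ with $\sum\chi_j=1$ near $\supp\chi$ and $|\nabla^k\chi_j|\le Ch_j^{-k}$ for $k\le2$.

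On $B_j^*$ we have $\kappa\asymp\kappa(y_j)$, and $\tau\psi$ differs from its affine Taylor polynomial at $y_j$ by $O(1)$. The substitution $y=y_j+h_jA(y_j)^{1/2}z$ preserves the form of \eqref{eq}. By \eqref{c3} it leads to the hypotheses of Lemma \ref{approx}, with $\sigma\asymp\tau^{1/2}$ and with $C\eps\kappa(y_j)$ in place of $\eps$. We obtain $u_j$ with $\dv(A(y_j)\nabla u_j)=0$ in $B_j'=B(y_j,3h_j/2)$ and
\begin{equation}\label{loc1}
\|u-u_j\|_{B_j'}+\tau^{-1}\||y|\nabla(u-u_j)\|_{B_j'}\le C\eps\|\kappa u\|_{B_j^*}.
\end{equation}
The weight varies by a bounded factor on balls of radius $|y_j|/\tau$. Interior estimates on such balls give
\begin{equation}\label{loc2}
\||y|^k\nabla^ku_j\|_{B(y_j,h_j)}\le C\tau^k\|u\|_{B_j^*},\qquad k=0,1,2 .
\end{equation}
Set $\tilde u=\sum\chi_ju_j$. Near $\supp\chi$,
\[
\mathcal L\tilde u=\sum_j\chi_j\dv\big((A-A(y_j))\nabla u_j\big)+\sum_j[\mathcal L,\chi_j](u_j-u).
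\]
Since $|A-A(y_j)|\le C\eps\kappa\tau^{-1/2}$ on $B_j^*$, \eqref{loc1} and \eqref{loc2} give
\[
\|u-\tilde u\|_{\supp\chi}+\tau^{-3/2}\||y|^2\mathcal L\tilde u\|_{\supp\chi}\le C\eps\|\kappa u\|_\Omega .
\]
For large $\tau$, the balls $B_j^*$ that meet $\supp\nabla\chi$ lie in $\Omega\setminus\Omega'$. Hence
$\||y|^2[\mathcal L,\chi]\tilde u\|_\Omega\le C\tau\|u\|_{\Omega\setminus\Omega'}$ by \eqref{loc2}. Applying \eqref{L2} to $\chi\tilde u$, we find
\[
\|\kappa^{1/2}u\|_{\Omega'}\le C\eps\|\kappa^{1/2}u\|_{\Omega'}+C(\eps+\tau^{-1/2})\|u\|_{\Omega\setminus\Omega'} .
\]
This implies \eqref{carleq}.
\end{proof}

\subsection{A doubling inequality}

\begin{lemma}\label{doub}
There are $\eps_1,C>0$ such that the following holds for $\eps\le\eps_1$. Let $u$ be an $\eps$-solution in $B_8$ with $\|u\|_{L^2(B_8)}=2^N\|u\|_{L^2(B_{1/2})}>0$. Let $0<r\le1$, $0<\vartheta\le1$ and $\tau_1\ge1$ satisfy
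\begin{equation}\label{dhyp}
[W]_{h/\sqrt{\tau_1}}\le\eps\vartheta h^\vartheta\qquad\text{for }r\le h\le1 .
\end{equation}
Then $M(y_0,2r)\le C^{N+\tau_1}M(y_0,r)$ for all $|y_0|\le1/2$.
\end{lemma}

\begin{proof}
Make the substitution $y\mapsto y_0+A(y_0)^{1/2}y$, whose linear part is $I+O(\eps)$. Then $A(0)=I$, and $\mathcal I(h)=\int_{B_h}|u|^2$ satisfies $\mathcal I(6)\le C4^N\mathcal I(2)$. It suffices to prove $\mathcal I(3r)\le C^{N+\tau_1}\mathcal I(r/2)$.

Take $\Omega=\{r/4<|y|<6\}$, $\Omega'=\{r/2<|y|<4\}$, and
\[
\kappa=\tfrac1{32}\big(|y|+r|y|^{-1}+\vartheta|y|^\vartheta\big),\qquad\lambda=\kappa/2 .
\]
The integral of $\kappa\ud\ell$ across $\Omega$ is at most $1/2$. So there is $\psi=\psi(\ell)$ with $\partial_\ell^2\psi=\kappa$ and $-1\le\partial_\ell\psi\le-1/2$. Conditions \eqref{c1} and \eqref{c2} hold with an absolute $K$. By \eqref{dhyp}, condition \eqref{c3} holds for all $\tau\ge\tau_1$, with $C\eps$ in place of $\eps$.

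The radial function $G=\kappa e^{2\tau\psi}|y|^{-2}$ satisfies $-5\tau\le\partial_\ell\log G\le-\tau$, and $\kappa\ge1/32$ on $\Omega\setminus\Omega'$. Thus \eqref{carleq} gives
\begin{equation}\label{dG}
G(h)\mathcal I(h)\le C_1G(r/4)\mathcal I(r/2)+C_1G(4)\mathcal I(6),\qquad r/2\le h\le4 .
\end{equation}
Take $\tau=C(N+\tau_1)$ with $C$ large. Since $G(2)\ge2^\tau G(4)$, the last term in \eqref{dG} is at most $\frac12G(2)\mathcal I(2)$. By \eqref{dG} with $h=2$, it is therefore at most $C_1G(r/4)\mathcal I(r/2)$. Now \eqref{dG} with $h=3r$ gives $\mathcal I(3r)\le2C_1\,12^{5\tau}\mathcal I(r/2)$.
\end{proof}

\section{The doubling index in codimension two}\label{s4}

\subsection{Logarithmic limits}
Let $D$ be a ball or $\R^n$, and let $N_k\to\infty$ and $\eps_k\to0$. Suppose that in each ball $B\Subset D$, for large $k$, $u_k$ is an $\eps_k$-solution with $\|u_k\|_{L^2(B)}\le e^{C_BN_k}$. Define
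\[
\phi(y)=\lim_{r\to0}\limsup_{k\to\infty}N_k^{-1}\log\|u_k\|_{L^2(B(y,r))}\in[-\infty,\infty).
\]
This function is upper semicontinuous. If $w$ is continuous and $U\Subset D$ is open, a finite covering argument gives
\begin{equation}\label{lap}
\sup_U(\phi-w)\le\limsup_k N_k^{-1}\log\|e^{-N_kw}u_k\|_{L^2(U)}\le\max_{\overline U}(\phi-w).
\end{equation}
The second inequality also holds with any compact set in place of $U$. Put $\Phi_z(\ell)=\max\{\phi(y):|y-z|\le e^\ell\}$.

\begin{lemma}\label{visc}
Let $w$ be smooth near $y_0\in D\setminus\{0\}$, with $\bar\nabla w(y_0)\ne0$. Set $e_0=\bar\nabla w/|\bar\nabla w|$, and suppose that at $y_0$
\begin{equation}\label{barrier}
w''(e_0,e_0)+w''(e,e)<0\qquad\text{for every unit vector }e\perp e_0 .
\end{equation}
Then $\phi-w$ has no finite local maximum at $y_0$. Moreover, each $\Phi_z$ is convex.
\end{lemma}

\begin{proof}
Suppose there is such a maximum. After adding $|y-y_0|^4$ and a constant to $w$, we may assume that it is strict and equal to $0$. Let $\psi=-w$ and $\kappa=1$. By \eqref{barrier}, there is a constant $\lambda$ with $-\psi''(e,e)<\lambda<\psi''(e_0,e_0)$ at $y_0$ for all unit $e\perp e_0$. Then \eqref{c1} and \eqref{c2} hold, for large $K$, on a small ball $\Omega$ around $y_0$. Let $\Omega'$ be a smaller concentric ball. For large $k$, \eqref{carleq} applies to $u_k$ with $\tau=N_k$. By \eqref{lap} it gives $0\le\max_{\overline\Omega\setminus\Omega'}(\phi-w)$, a contradiction.

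For convexity, translate so that $z=0$. Let $h$ be smooth on $[\ell_1,\ell_2]$, with $h'>0$, $h''<0$ and $h(\ell_i)\ge\Phi_0(\ell_i)$. The function $w=h(\ell)$ satisfies \eqref{barrier}, so $\phi-w$ has no positive maximum on the annulus $\ell_1\le\ell\le\ell_2$. Hence $\Phi_0\le h$ on $[\ell_1,\ell_2]$. Since $\Phi_0$ is nondecreasing, its chords are limits of such functions $h$.
\end{proof}

\begin{lemma}\label{rigid}
Let $D=\R^n$. Suppose that $\Phi_{z_i}(\ell)=\ell+c_i$ for all large $\ell$ and $i=0,\dots,n-1$, where $c_i\in\R$. Then $z_0,\dots,z_{n-1}$ are affinely dependent.
\end{lemma}

\begin{proof}
Suppose they are independent. The inclusions $B(z_i,r)\subset B(z_j,r+|z_i-z_j|)$, with $r\to\infty$, show that all $c_i$ are equal. We may assume $c_i=0$ and $z_0=0$. For large $|y|$ we then have $\phi(y)\le\log|y-z_i|$ for every $i$. The contact set $\mathcal C=\{\phi(y)=\log|y|\}$ meets every large sphere centred at $0$. At a distant point $y=r\theta\in\mathcal C$ we have $|y|\le|y-z_i|$, that is,
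\begin{equation}\label{lune}
\theta\cdot z_i\le|z_i|^2/(2r),\qquad i=1,\dots,n-1 .
\end{equation}

We construct a function on the sphere that is strictly concave at all such $\theta$. Let $\theta'$ be the orthogonal projection of $\theta$ on the hyperplane spanned by $z_1,\dots,z_{n-1}$. Choose $c>0$ such that $\sum_i|\theta\cdot z_i|\ge4c|\theta'|$ for all $\theta$, and set
\[
\Lambda(\theta)=-\sum_i\theta\cdot z_i,\qquad b(\theta)=\Lambda(\theta)-c|\theta'|^2 .
\]
Under \eqref{lune}, $\Lambda(\theta)\ge4c|\theta'|-C/r$. If $e\perp\theta$ is a unit vector, then $|e'|^2+|\theta'|^2\ge1$, because the hyperplane has a single normal direction. Differentiating twice along the great circle through $\theta$ in the direction $e$, we get
\begin{equation}\label{conc}
\begin{aligned}
b''(e,e)&=-\Lambda(\theta)-2c\big(|e'|^2-|\theta'|^2\big)\\
&\le-\Lambda(\theta)-2c+4c|\theta'|^2\le-2c+C/r .
\end{aligned}
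\end{equation}

Fix $S$ with $cS^2/2>2\max|b|$. For large $\ell_*$, consider
\[
G=b(\theta)+\tfrac c2(\ell-\ell_*)^2\qquad\text{on }\mathcal A=\{|\ell-\ell_*|\le S\}.
\]
By \eqref{conc}, at each point of $\mathcal C\cap\mathcal A$,
\begin{equation}\label{conc2}
G''(\partial_\ell,\partial_\ell)+G''(e,e)\le-c/2\qquad\text{for every unit }e\perp\partial_\ell .
\end{equation}
For $\eta>0$, let $y_\eta$ maximize $\phi-\ell-\eta G$ on $\mathcal A$. Compare its value with that at a point of $\mathcal C\cap\{\ell=\ell_*\}$, and use $\phi-\ell\le0$. This gives $G(y_\eta)\le\max|b|$ and $(\phi-\ell)(y_\eta)=O(\eta)$. The first bound shows that $y_\eta$ is interior to $\mathcal A$. The second, with upper semicontinuity, shows that the limit points of $y_\eta$ as $\eta\to0$ belong to $\mathcal C$.

For $w=\ell+\eta G$ we have $w''=\eta G''$ and $e_0=\partial_\ell+O(\eta)$. By \eqref{conc2}, condition \eqref{barrier} holds at $y_\eta$ for small $\eta$. This contradicts Lemma \ref{visc}.
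\end{proof}

\subsection{Almost monotonicity and cone splitting}
We use two standard facts. First, by Caccioppoli's inequality and \eqref{sob}, an $L^2$-bounded sequence of $\eps_k$-solutions with $\eps_k\to0$ has a subsequence converging in $L^2_{loc}$ to a harmonic function. Second, a harmonic function satisfies $M(y,r)^2=\sum_{j\ge0}a_jr^{2j}$, where $a_j\ge0$ comes from the homogeneous part of degree $j$ about $y$. Thus
\begin{equation}\label{cs}
M(y,r)^2\le M(y,2r)M(y,r/2),
\end{equation}
with equality only if the function is a homogeneous polynomial about $y$.

\begin{lemma}\label{mono}
For $\alpha,\eta\in(0,1)$ there is $\eps>0$ such that the following holds. Let $u$ be an $\eps$-solution in $B(y,2r)$ with $M(y,2r)\le2^NM(y,r)$, where $N\ge\alpha$. Then $M(y,r)\le2^{(1+\eta)N}M(y,r/2)$. If $N=\alpha$, then $M(y,r)\le2^\alpha M(y,r/2)$.
\end{lemma}

\begin{proof}
Rescale to $y=0$, $r=1$, and take counterexamples with $\eps_k\to0$ and $M(0,1)=1$.

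If $N_k\to N<\infty$ along a subsequence, we obtain a harmonic limit with $M(0,1)=1$ and $M(0,2)\le2^N$. For the first assertion, $M(0,1/2)\le2^{-(1+\eta)N}$, contrary to \eqref{cs}. For the second, equality holds in \eqref{cs} and $M(0,2)=2^\alpha$. The limit is then a homogeneous polynomial of degree $\alpha\in(0,1)$, which is impossible.

If $N_k\to\infty$, form the logarithmic limit in $B_2$. By \eqref{lap}, $\Phi_0(0)\ge0$, while $\Phi_0(\ell)\le\log2$ for $\ell<\log2$ and $\Phi_0(\ell)\le-(1+\eta)\log2$ for $\ell<-\log2$. This contradicts the convexity of $\Phi_0$.
\end{proof}

Taking $2^N=\max(2^\alpha,M(y,2r)/M(y,r))$ gives, for small $\eps$, the three-ball inequality
\begin{equation}\label{three}
M(y,r)\le CM(y,r/2)^{1/3}M(y,2r)^{2/3}.
\end{equation}
In particular, a nonzero $\eps$-solution does not vanish on any ball. For such a solution and fixed $\alpha$, define the truncated doubling index
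\[
N(y,r)=\max\Big(\alpha,\ \log_2\frac{M(y,2r)}{M(y,r)}\Big).
\]
Lemma \ref{mono} says that
\begin{equation}\label{am}
N(y,r/2)\le(1+\eta)N(y,r),\qquad N(y,r)=\alpha\ \Longrightarrow\ N(y,r/2)=\alpha .
\end{equation}

\begin{lemma}\label{split}
Let $\alpha\in(0,1)$ and $\rho=2^{-J}$, where $J\ge1$ is an integer. There are a positive multiple $L$ of $J$ and $\beta,\eps\in(0,1)$ such that, for every nonzero $\eps$-solution of type (E) or (G) in $B_{2^{L+2}}$, the set
\[
\big\{y\in\Sigma\cap\overline B_1:\ N(y,1)>\alpha,\ \ N(y,1)\ge(1-\beta)N(y,2^L)\big\}
\]
lies within distance $\rho$ of an affine subspace of dimension $n-2$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples $u_k$ of one type with $L=kJ$ and $\beta=1/k$. Take $\eps_k\to0$ so small that \eqref{am} holds with $(1+\eta)^L\le1+1/k$. The set in question contains points $z_0^k,\dots,z_{n-1}^k$, each at distance at least $\rho$ from the affine span of the preceding ones. Along a subsequence they converge to affinely independent points $z_i\in\Sigma$.

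Put $N_k^i=N(z_i^k,1)>\alpha$. By \eqref{am}, uniformly for $0\le j\le L$,
\begin{equation}\label{pinch}
\log_2\frac{M(z_i^k,2^{j+1})}{M(z_i^k,2^j)}=(1+o(1))N_k^i .
\end{equation}
For any $i,i'$ and $1\le j\le L$ we have $M(z_i^k,2^j)\le CM(z_{i'}^k,2^{j+1})$. Hence
\[
\frac{M(z_i^k,2^L)}{M(z_i^k,4)}\le C\,\frac{M(z_{i'}^k,2^{L+1})}{M(z_{i'}^k,2)} .
\]
With \eqref{pinch}, this gives $(L-2)N_k^i\le(1+o(1))LN_k^{i'}+C$. Therefore $N_k^i=(1+o(1))N_k$, where $N_k=N_k^0$. Normalize $M(z_0^k,1)=1$. The same comparison of balls shows that $|\log M(z_i^k,1)|\le CN_k$ for all $i$.

Suppose that $N_k\to N<\infty$ along a subsequence. We obtain a nonzero entire harmonic limit $u$ with $M(z_i,2^j)=2^{jN}M(z_i,1)$ for $j\ge0$. By the equality case of \eqref{cs}, $u$ is homogeneous of degree $N\ge\alpha$ about every $z_i$. Subtracting Euler's identities gives $(z_i-z_0)\cdot\nabla u=0$. Thus $u$ is a harmonic function of one variable:
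\[
u(y)=b_0+b_1\,(\mathbf n\cdot y),\qquad b_0,b_1\in\R^m,
\]
where $\mathbf n$ is normal to the hyperplane through the $z_i$. For type (E) this hyperplane is $\{t=0\}$, and evenness gives $b_1=0$. For type (G), $u$ is curl free and divergence free. So $b_1$ is both parallel and orthogonal to $\mathbf n$, and again $b_1=0$. In both cases $u$ is constant, contradicting $N>0$.

Suppose now that $N_k\to\infty$. Pass to a subsequence with $N_k^{-1}\log M(z_i^k,1)\to c_i$, and form the logarithmic limit in $\R^n$. By \eqref{pinch} and \eqref{lap}, for each $j\ge0$, $\Phi_{z_i}(\ell)$ is at most $c_i+j\log2$ when $\ell<j\log2$, and at least this value when $\ell>j\log2$. The function $\Phi_{z_i}$ is convex and finite on $(0,\infty)$, hence continuous there. So it agrees with $c_i+\ell$ at all the points $j\log2$, $j\ge1$, and by convexity on $[\log2,\infty)$. This contradicts Lemma \ref{rigid}.
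\end{proof}

\subsection{Proof of Proposition \ref{interp}}
We may normalize $\|u\|_{L^2(B_{1/2})}=1$ and write $\|u\|_{L^2(B_8)}=2^N$. Set $a=\min(s-n+2,1)$ and $\alpha=a/8$, so that $\nu(B(y,r))\le r^{n-2+a}$ for $r\le1$.

The constants are chosen in the following order. First fix $\rho=2^{-J}$ with $2C_n\rho^{a/2}\le1/2$, where $C_n$ is the dimensional covering constant of Step 1. Lemma \ref{split} then gives $L=lJ$ and $\beta$. Set $c=a\beta/(8l)$, and choose $\eta$ with $(1+\eta)^J\le e^c\le2$. Finally, take $\eps$ small enough for Lemmas \ref{doub}, \ref{mono} and \ref{split}.

For $y\in\Sigma\cap\overline B_{1/2}$, put $r_j=\rho^j$ and $N_j=N(y,r_j)$. Call $j$ \emph{pinched} for $y$ if
\[
j\ge l,\qquad N_j>\alpha,\qquad N_j\ge(1-\beta)N_{j-l},
\]
and \emph{free} otherwise.

\emph{Step 1: most points have many free scales.} Let $F_k$ be the set of points with at most $l+ak/4$ free indices in $\{0,\dots,k-1\}$. Fix one of the at most $2^k$ possible sets of free indices. We cover the corresponding points by closed balls of radii $r_0,r_1,\dots,r_k$ in turn, with centres in $\Sigma\cap\overline B_{1/2}$.

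At a free index $j$, each ball of radius $r_j$ is replaced by at most $C_n\rho^{-n}$ balls of radius $r_{j+1}$. At a pinched index, Lemma \ref{split}, rescaled to that ball, shows that $C_n\rho^{2-n}$ balls suffice. The lemma applies because $2^{L+2}r_j\le4$. Consequently,
\[
\nu(F_k)\le C(2C_n)^k\rho^{-(n-2)k-2l-ak/2}\rho^{(n-2+a)k}\le C2^{-k}.
\]
There is therefore $k_0\le C\log(1/\gamma)$ such that the complement $\mathcal G$ of $\bigcup_{k\ge k_0}F_k$ in $\Sigma\cap\overline B_{1/2}$ has $\nu(\mathcal G)\ge\gamma/2$.

\emph{Step 2: the index decays on $\mathcal G$.} Let $y\in\mathcal G$ and $k\ge k_0$, and suppose that $N_k>\alpha$. By \eqref{am}, all the earlier $N_j$ exceed $\alpha$. Hence more than $ak/4$ indices $j\in[l,k)$ satisfy $N_j<(1-\beta)N_{j-l}$. At least $ak/(4l)$ of them are congruent modulo $l$, so that their intervals $(j-l,j]$ are disjoint. At all remaining steps we use $N_{j+1}\le e^cN_j$. This gives
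\[
N_k\le e^{ck}(1-\beta)^{ak/(4l)}N_0\le e^{-ck}N_0 .
\]
Here $N_0\le C(N+1)$, because $B_{1/2}\subset B(y,1)$ and $B(y,2)\subset B_8$.

For $k<k_0$ we use Lemma \ref{doub}. Choose $\tau_\gamma\ge1$ with $\Theta(\tau_\gamma^{-1/2})\le\eps r_{k_0}$. Then \eqref{dhyp} holds for $r\ge r_{k_0}$, with $\tau_1=\tau_\gamma$ and $\vartheta=1$. If $\Theta(r)=C_0r^\vartheta$, we only need $C_0\tau_\gamma^{-\vartheta/2}\le\eps\vartheta$, which does not involve $\gamma$. In either case $N_k\le C(N+\tau_\gamma)$. Altogether, for every $k$,
\[
\sum_{j<k}N_j\le\alpha k+CQ,\qquad Q=(N+\tau_\gamma)\log(1/\gamma).
\]
At the dyadic radii between $r_{j+1}$ and $r_j$, the index is at most $2N_j$. Therefore
\begin{equation}\label{low}
M(y,r_k)\ge2^{-2J\sum_{j<k}N_j}M(y,1)\ge e^{-CQ}r_k^{a/4},\qquad y\in\mathcal G,\ k\ge0 .
\end{equation}

\emph{Step 3: passing to the trace.} Combining \eqref{low}, \eqref{trace} and Caccioppoli's inequality, we get
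\[
(\gamma/2)^{1/2}e^{-CQ}r_k^{a/4}\le\|u\|_{L^2(\nu)}+C2^Nr_k^{a/2}.
\]
Take the least $k$ for which the last term is at most half of the left side. Then $r_k\ge e^{-C'Q}$, and so, for a larger constant $C$,
\[
1\le\big(e^{\tau_\gamma}2^N\big)^{C\log(1/\gamma)}\|u\|_{L^2(\nu)} .
\]
Raising this to the power $\delta=(1+C\log(1/\gamma))^{-1}$ gives \eqref{interpeq}.\qed

\section{Spectral analysis}\label{s5}

H\"older's and Sobolev's inequalities on a covering by balls of radius $r$ give
\[
\int_{\R^d}|V||f|^2\le C[V]_r\big(\|\nabla f\|_2^2+r^{-2}\|f\|_2^2\big).
\]
By \eqref{Hg} and \eqref{HV}, the quadratic form of $H$ is thus closed and bounded below on $H^1(\R^d)$. We take $H$ to be the associated self-adjoint operator.

\begin{proposition}\label{ext}
Let $f=\Pi_\mu f$ and $u(\cdot,t)=\cosh(t\sqrt H)f$. Then $u$ is even in $t$, belongs to $H^1_{loc}(\R^n)$, and solves \eqref{eq} with
\[
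A=\operatorname{diag}(\varrho g^{-1},\varrho),\qquad\Gamma=0,\qquad W=\varrho V .
\]
If $\nu$ satisfies \eqref{thick} and is placed on $\{t=0\}$, the trace of $u$ is $f$, $\nu$-almost everywhere. Moreover,
\begin{equation}\label{energy}
\|f\|_2\le C\|u\|_{L^2(\R^d\times(-1,1))},\qquad\|u\|_{L^2(\R^d\times(-2,2))}\le Ce^{2\sqrt{\mu_+}}\|f\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
The function $\lambda\mapsto\cosh(t\sqrt\lambda)$ is entire, and $f$ has bounded spectral support. So $u$ is smooth in $t$ with values in $D(H)\subset H^1(\R^d)$, and $\partial_t^2u=Hu$. This is the stated equation.

Mollification in $x$ approximates $u$ in $H^1_{loc}(\R^n)$, and $f$ in $H^1(\R^d)$, by smooth functions. The two traces therefore agree, by continuity.

Finally, $|\cosh(t\sqrt\lambda)|\le e^{|t|\sqrt{\mu_+}}$ for $\lambda\le\mu$, and $\int_{-1}^1\cosh^2(t\sqrt\lambda)\ud t\ge1/2$ for all real $\lambda$. The spectral theorem gives \eqref{energy}.
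\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{grad}}\label{s6}

In both proofs we use the affine maps $\Psi_y(z)=y+r_*A(y)^{1/2}z$, with a fixed small $r_*$, and the ellipsoids $\mathcal E(y,h)=\Psi_y(B_h)$. We have $\mathcal E(y',1/2)\subset\mathcal E(y,1)$ when $|y-y'|\le cr_*$, so \eqref{three} can be iterated along chains of these ellipsoids.

We also use Frostman's lemma \cite[Theorem 8.8]{Ma}. A Borel set $E$ carries a compactly supported measure with $\nu(B(y,r))\le r^s$ for all $y,r$, and with mass at least $c\,\mathcal H^s_\infty(E)$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $f=\Pi_\mu f$, and let $u$ be given by Proposition \ref{ext}, regarded as $\R^2$-valued. By \eqref{Hg} and \eqref{HV}, we can choose $r_*$, independent of $y$ and $\gamma$, so that $u\circ\Psi_y$ is an $\eps$-solution in $B_8$ for every $y$. It is of type (E) when $y\in\{t=0\}$. The rescaled potentials have a common majorant $\Theta$, which is a power if $V$ is subcritical.

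For $k\in\Z^d$, set
\[
Q_k=(k+[0,1]^d)\times(-1,1),\quad B_k^*=B(k,R+d+2)\subset\R^d,\quad Q_k^*=B_k^*\times(-2,2).
\]
Cover $B(k,R)\times\{0\}$ by a bounded number of ellipsoids $\mathcal E(y,1/2)$ centred in that set. One of them, say $\mathcal E_k$, has $\nu(\mathcal E_k)\ge c\gamma$. A fixed multiple of the pull-back of $\nu|_{\mathcal E_k}$ is admissible in Proposition \ref{interp}, where $s>d-1=n-2$. We obtain
\[
\|u\|_{L^2(\mathcal E_k)}\le Ce^{\tau}\|f\|_{L^2(B_k^*,\nu)}^{\delta}\|u\|_{L^2(Q_k^*)}^{1-\delta},
\]
with $\tau=\tau_{c'\gamma}$ and $\delta^{-1}\le C\log(1/\gamma)$.

Iterating \eqref{three} along chains of bounded length gives
\[
\|u\|_{L^2(Q_k)}\le C\|u\|_{L^2(\mathcal E_k)}^{\delta_0}\|u\|_{L^2(Q_k^*)}^{1-\delta_0},
\]
with $\delta_0>0$ independent of $k$ and $\gamma$. Put $\delta_1=\delta\delta_0$. We combine the two inequalities, square, and sum over $k$ by H\"older's inequality, as in \cite{LeM}. The sets $B_k^*$ have bounded overlap, so
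\[
\|u\|_{L^2(\R^d\times(-1,1))}\le Ce^\tau\|f\|_{L^2(\nu)}^{\delta_1}\|u\|_{L^2(\R^d\times(-2,2))}^{1-\delta_1}.
\]
By \eqref{energy},
\[
\|f\|_2\le\big(Ce^{\tau+2\sqrt{\mu_+}}\big)^{1/\delta_1}\|f\|_{L^2(\nu)}\le\gamma^{-C(\tau+\sqrt{\mu_+})}\|f\|_{L^2(\nu)} .
\]
This is \eqref{spec} with $C_\gamma=\gamma^{-C\tau}$. For subcritical $V$, $\tau$ does not depend on $\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\nu_k$ be a Frostman measure on $\omega\cap B(k,R)$. Its mass lies between $c\gamma$ and $R^s$. A fixed multiple of $\sum_k\nu_k$ satisfies \eqref{thick} with $R+d$ and $c'\gamma$ in place of $R$ and $\gamma$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grad}]
By interior regularity, $v\in H^2_{loc}\cap C^1$, and $\sup_{\mathcal K}|\nabla v|\le C\|\nabla v\|_{L^2(\mathcal K')}$ for a compact connected neighbourhood $\mathcal K'\subset\Omega$ of $\mathcal K$. By continuity we may assume that $E$ is closed.

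For $y\in\mathcal K'$, the function $\tilde v=v\circ\Psi_y$ solves $\dv(\tilde A\nabla\tilde v)=0$ in $B_8$, with $\tilde A(0)=I$ and $\|\nabla\tilde A\|_\infty\le Cr_*$. The components of $u=\nabla\tilde v$ satisfy
\[
\dv\big(\tilde A\nabla u_j+(\partial_j\tilde A)u\big)=0 .
\]
Thus, for small $r_*$, $u$ is an $\eps$-solution of type (G).

A Frostman measure on $E$ gives mass at least $c\gamma$ to some $\mathcal E(y,1/2)$ with $y\in\mathcal K$. Proposition \ref{interp}, with $\Theta=0$, yields
\[
\|\nabla v\|_{L^2(\mathcal E(y,1/2))}\le C\Big(\sup_E|\nabla v|\Big)^\delta\Big(\sup_\Omega|\nabla v|\Big)^{1-\delta},\qquad\delta^{-1}\le C\log(1/\gamma).
\]
A bounded number of applications of \eqref{three} transfers this estimate to $\|\nabla v\|_{L^2(\mathcal K')}$, at the cost of multiplying $\delta$ by a fixed constant. The theorem follows.
\end{proof}

\end{document}
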